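# Gaussian upper bounds and sharp velocity tails for the inhomogeneous Boltzmann equation under hydrodynamic bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Imbert, Mouhot and Silvestre proved polynomial decay in velocity for solutions of the inhomogeneous non-cutoff Boltzmann equation whose mass, energy and entropy densities are controlled. They asked whether Gaussian upper bounds propagate and whether exponential bounds appear. We prove both. Gaussian bounds propagate uniformly in time for hard and moderately soft potentials. For hard potentials, every such solution acquires the tail $\exp(-c\min\{|v|^2,(t|v|^\gamma)^{1/(1-s)}\})$, and this profile is optimal. We also prove Gaussian bounds for hard spheres. As a consequence, the Deng–Hani–Ma derivation of the equation holds as long as the mass and energy densities stay bounded. The proofs adapt a weight that Lin, Wang and Wu introduced for hard spheres near equilibrium.

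## 1. Introduction

Let $d\ge2$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. We study nonnegative solutions of

$$\partial_tf+v\cdot\nabla_xf=Q(f,f):=\int_{\mathbb R^d}\int_{\mathbb S^{d-1}}\big[f(v')f(v_*')-f(v)f(v_*)\big]\,|v-v_*|^\gamma b(\theta)\,d\sigma\,dv_* \tag{1.1}$$

with $f(0)=f_0$. Here $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. After the usual symmetrization, $b$ is supported in $\theta\le\pi/2$.

Except in Theorem 4 and its consequences, $x\in\mathbb T^d$ and the kernel has no angular cutoff:

$$b_0\,\theta^{1-d-2s}\le b(\theta)\le b_1\,\theta^{1-d-2s}\ \text{ on }(0,\tfrac\pi2],\qquad b_0>0,\quad 0<s<1,\quad \gamma>-d,\quad \gamma+2s\le2 .$$

The *hydrodynamic bounds* state that, for all $(t,x)$,

$$\int f\,dv\ge m_0>0,\qquad \int f\langle v\rangle^2dv\le E_0,\qquad \int f\log f\,dv\le H_0. \tag{H}$$

Following [IMS1], a *classical solution* on $[0,T]$ is continuous, differentiable in $(t,x)$, twice differentiable in $v$, satisfies (1.1) everywhere, and has $\langle v\rangle^kf$ bounded for every $k$. The last condition is only qualitative: no estimate below depends on these bounds. By *the data* we mean $d$, the parameters of the kernel, and $m_0,E_0,H_0$. The data do not include $T$.

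### 1.1 Previous results

Assume (H) and $0\le\gamma+2s\le2$. Silvestre [S] proved an $L^\infty$ bound. Imbert, Mouhot and Silvestre [IMS1] proved that bounds $f\le C\langle v\rangle^{-q}$ propagate for large $q$, and that they appear when $\gamma>0$. They also proved a Gaussian *lower* bound [IMS2]. Imbert and Silvestre [IS] then obtained $C^\infty$ estimates. The first open question in [IMS1, §1.7] reads:

> "The most desirable result would be to obtain the appearance of exponential upper bounds on $\sup_{x,v} f e^{C|v|^\kappa}$ or the propagation of Gaussian upper bound $\sup_{x,v} f e^{C|v|^2}$ […]. This seems to require new techniques."

The later large-data decay estimates [HST, IL, GHS] are also polynomial, and to my knowledge the question has remained open. Gaussian bounds under (H) are known for the Landau equation with moderately soft potentials [CSS].

More is known for *spatially homogeneous* solutions with hard potentials. With cutoff, Gaussian moments [B] and pointwise Gaussian bounds [GPV] propagate. Without cutoff, Fournier [F] proved propagation of Gaussian moments and creation of exponential moments of order $\min\{\gamma/(1-s),2\}$. He gave a heuristic argument that this order is optimal. Weighted moment bounds are converted into pointwise bounds in [GPT]. These results rest on moment inequalities, which the transport term prevents one from using at fixed $x$.

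For the inhomogeneous *cutoff* equation, He, Jiang, Kim, Lee and Park [HJKLP] obtain uniform polynomial and stretched-exponential bounds. They assume a bound on a weighted norm $\int W(v)\sup_xf\,dv$, which is stronger than a bound on the local moments. Zhu [Z] proves unconditional polynomial bounds for hard spheres in one space dimension.

### 1.2 New results

The first two theorems answer the question of [IMS1].

**Theorem 1 (propagation).** *Let $0\le\gamma+2s\le2$, and let $f$ be a classical solution satisfying (H). If $f_0\le Ae^{-a|v|^p}$ with $a>0$ and $0<p\le2$, then*

$$f(t,x,v)\le Ce^{-c|v|^p}\quad\text{on }[0,T]\times\mathbb T^d\times\mathbb R^d,$$

*where $C,c>0$ depend only on the data and $A,a,p$. The conclusion also holds for $\gamma+2s<0$ under the extra assumption $f\le K_0\langle v\rangle^{-d-1}$, with constants depending also on $K_0$.*

**Theorem 2 (appearance).** *Let $\gamma>0$, and let $f$ be a classical solution satisfying (H). Then, for $0<t\le T$,*

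$$f(t,x,v)\le C\big(1+t^{-d/(2s)}\big)\exp\Big(-c\min\big\{|v|^2,\ (t|v|^\gamma)^{1/(1-s)}\big\}\Big),$$

*where $C,c>0$ depend only on the data.*

The next theorem shows that this profile is sharp. It holds for every solution of the standard weak formulation (5.1), including smooth solutions and the homogeneous weak solutions of [F].

**Theorem 3 (optimality).** *Let $\gamma\ge0$, and let $f$ be a weak solution with $\int f\langle v\rangle^2dv\le E_0$. There are $c,C>0$, depending only on $d$, the kernel and $E_0$, such that for all $U\ge1$ and $0<t\le T$,*

$$\iint_{U\le|v|\le4U}f(t)\,dx\,dv\ \ge\ c\,\exp\big(-C(tU^\gamma)^{1/(1-s)}\big)\iint_{2U\le|v|\le3U}f_0\,dx\,dv .$$

For example, suppose $f_0\ge c\exp(-\log^2\langle v\rangle)$, which is compatible with decay faster than every power. Then $\iint f(t)e^{a|v|^p}=\infty$ whenever $p>\gamma/(1-s)$ and $a>0$. For $\gamma>0$ the same holds when $p=\gamma/(1-s)$ and $a>Ct^{1/(1-s)}$. Thus the second entry of the minimum in Theorem 2 is optimal in both $v$ and $t$. This also proves the optimality suggested in [F]. The first entry is optimal because Maxwellians are solutions.

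For cutoff kernels no a priori boundedness of $f$ is needed. Assume

$$0\le\gamma\le1,\qquad 0\le b\le b_1,\qquad \textstyle\int b\,d\sigma>0. \tag{C}$$

This includes hard spheres in $d=3$. Write $Q(f,f)=Q^+(f,f)-\nu_ff$, where $\nu_f=(\int b\,d\sigma)\,f*|\cdot|^\gamma$. By a *mild solution* we mean a measurable $f\ge0$ that satisfies (1.1) in integrated form along almost every characteristic, together with the energy inequality $\iint f(t)\langle v\rangle^2\le\iint f_0\langle v\rangle^2<\infty$.

**Theorem 4 (cutoff kernels).** *Assume (C), and let $f$ be a mild solution on $[0,T]$ with $f_0\le Ae^{-a|v|^p}$, where $a>0$ and $0<p\le2$.*

*(a) If $x\in\mathbb T^d$ and (H) holds, then $f\le Ce^{-c|v|^p}$ a.e., with $C,c>0$ depending only on the data and $A,a,p$.*

*(b) Let $x\in\mathbb T^d$ or $\mathbb R^d$, let $p=2$, and assume only $\int f\langle v\rangle^2dv\le E_0$. Then $f\le R(t)e^{-|v|^2/R(t)^2}$ a.e., where $R(t)=R_0e^{Ct}$ and $R_0,C$ depend only on $d$, the kernel, $E_0$, $A$ and $a$.*

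### 1.3 Consequences

The external results in this subsection are not used in the proofs of Theorems 1–4.

**Two-sided Gaussian bounds.** For $0\le\gamma+2s\le2$, [IMS2] shows that (H) implies $f(\tau)\ge c_\tau e^{-C_\tau|v|^2}$ for each $\tau>0$, with constants depending only on $\tau$, the kernel and (H). Apply this after translations in time, and apply Theorem 1 with $p=2$. In the setting of [IMS2], a Gaussian upper bound on $f_0$ therefore gives

$$c_\tau e^{-C_\tau|v|^2}\le f(t,x,v)\le Ce^{-c|v|^2}\qquad\text{for all }t\ge\tau .$$

**The Boltzmann–Grad limit.** Let $f_0$ be a probability density on $\mathbb R^3\times\mathbb R^3$ with

$$\sum_{k\in\mathbb Z^3}\ \sup_{|x-k|\le1,\ v}e^{2\beta|v|^2}\big(f_0+|\nabla_xf_0|\big)<\infty$$

for some $\beta>0$. Deng, Hani and Ma [DHM, Theorem 1] prove that the correlation functions of the grand canonical hard-sphere gas converge in $L^1$ to the tensor powers of $f(t)$ on $[0,T]$, provided $e^{2\beta|v|^2}f$ is bounded on $[0,T]$. The condition on $f_0$ is preserved when $\beta$ decreases. By Theorem 4(b), *their hypothesis on the solution can be replaced by: $f$ is a mild solution whose mass and energy densities are bounded on $[0,T]$.*

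### 1.4 Method

For small perturbations of a Maxwellian with hard spheres, Lin, Wang and Wu [LWW, §5] use the weight $\exp(\kappa\langle v\rangle\min\{\langle v\rangle,t\})$. Its exponent is subadditive in the energy $|v|^2$, so the weight passes through a collision at no cost. Its growth in time is paid for by the collision frequency.

We use a weight $e^{\rho(|v|^2)}$ of this kind in a first-contact argument, in the tradition of [GPV, S, IMS1]. Two ingredients of [LWW] are missing here and must be replaced.

* There is no collision frequency. We show that slow collision partners damp the barrier at the rate $\lambda^s|v|^\gamma$, where $\lambda=|v|^2\rho'(|v|^2)$. Balancing this rate against $\partial_t\rho\approx\lambda/t$ gives the profile in Theorem 2. Formally setting $s=0$ and $\gamma=1$ recovers the weight of [LWW].
* There is no small parameter. We let the weight act only beyond a large speed $R$. The nonlinear effect of fast partners then has relative size $K/R$, where the amplitude $K$ of the barrier can be fixed *before* $R$.

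## 2. Preliminaries

Unless stated otherwise, $c$ and $C$ are positive constants depending only on the data. We write $V=\langle v\rangle$, and often use that $\langle\cdot\rangle$ is 1-Lipschitz.

Put $u=v_*'$ and $w=v'-v$. Then $w\perp v-u$ and $\tan(\theta/2)=|w|/|v-u|\le1$. In particular,

$$|v+w|^2=|v|^2+2u\cdot w+|w|^2\ \ge\ |v|^2-|u|^2. \tag{2.1}$$

Carleman's change of variables is $dv_*\,d\sigma=2^{d-1}|v-u|^{-1}|v-v_*|^{2-d}\,dw\,du$, where $dw$ is Lebesgue measure on $(v-u)^\perp$. Also $|v-u|\le|v-v_*|\le\sqrt2|v-u|$. Together with the cancellation lemma of [ADVW], this gives the standard representation (see [IMS1, §2.1])

$$Q(f,f)(v)=\int f(u)|v-u|^{\gamma+2s}\ \mathrm{p.v.}\!\int\big[f(v+w)-f(v)\big]\mu_{v-u}(dw)\,du+c_b\,f(v)\,(f*|\cdot|^\gamma)(v). \tag{2.2}$$

Here $0<c_b\le C$, and $\mu_h$ is an even measure on the disc $\{w\perp h,\ |w|\le|h|\}$ with density comparable to $|w|^{1-d-2s}$. The principal value amounts to averaging the integrand over $\pm w$. Integration in polar coordinates gives

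$$\int\min\{1,|w|^2/r^2\}\,\mu_h(dw)\le Cr^{-2s}\ \ (r>0),\qquad \int_{|w|\le r}|w|^2\mu_h(dw)\ge cr^{2-2s}\ \ (r\le|h|). \tag{2.3}$$

For $F\ge0$ we have the exchange formula

$$\int_{\mathbb R^d}\int_{h^\perp}F(h,w)\,dw\,dh=\int_{\mathbb R^d}\int_{w^\perp}F(h,w)\frac{|h|}{|w|}\,dh\,dw, \tag{2.4}$$

since both sides equal $\iint F\,|h|\,\delta(h\cdot w)\,dh\,dw$.

For $-d<j\le2$, $k>d+2$ and $0<r\le|v|$,

$$\int_{|u|\ge r}|u|^{-k}|v-u|^j\,du\le C_{j,k}\,r^{d-k}|v|^j. \tag{2.5}$$

Indeed, the ball $|u-v|\le|v|/2$ contributes at most $C|v|^{d+j-k}$. On the rest of the domain, $|v-u|^j\le C|v|^j|u|^2/r^2$.

We need three standard consequences of (H). First, $\int f\log_+f\,dv\le C$, so $f$ is uniformly integrable in $v$. Second,

$$\sup_v\int_{B(v,\delta V)}f\le\omega(\delta),\qquad \omega(\delta)\to0\ \text{ as }\delta\to0, \tag{2.6}$$

where $\omega$ depends only on the data. To see this, note that for $\delta\le1/2$ the integral is at most $4E_0/V^2$, while for bounded $V$ the ball has small measure.

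Third, for each $v$ there is a set $D_v\subset B(0,C)$ with

$$|D_v|\ge c,\qquad f\ge c\ \text{ on }D_v,\qquad c_1V\le|v-u|\le CV\ \text{ for }u\in D_v, \tag{2.7}$$

where $0<c_1\le1/2$ depends only on the data. Indeed, for $L$ large the set $\{|u|\le L,\ f(u)\ge L^{-d-1}\}$ carries mass at least $m_0/2$. By uniform integrability its measure is bounded below. Removing a small ball of fixed radius around $v$ gives $D_v$.

The next lemma is a version of the nonlinear coercivity estimate of [S, IMS1]. We include a direct proof.

**Lemma 5.** *Let $f=f(v)$ satisfy (H). For $v\in\mathbb R^d$ and $m>0$, put $X=mV^{d+1}$. Then*

$$\int f(u)|v-u|^{\gamma+2s}\int_{|w|\le V/2}\big(m-f(v+w)\big)_+\,\mu_{v-u}(dw)\,du\ \ge\ mV^\gamma\big(cX^{2s/d}-C\big).$$

*Proof.* Let $0<r\le c_1V$. Restrict the integral to $u\in D_v$ and $r/2\le|w|\le r$. It is then at least $cV^{\gamma+2s}r^{1-d-2s}J$, where

$$J=\int_{D_v}\int_{w\perp v-u,\ r/2\le|w|\le r}\big(m-f(v+w)\big)\,dw\,du .$$

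Every hyperplane section of $D_v$ has measure at most $C$. Hence (2.4), with $h=u-v$, gives

$$J\ge cmr^{d-1}-\frac{CV}r\int_{B(v,V/2)}f\ \ge\ cmr^{d-1}-\frac C{rV}.$$

Take $r=C_2VX^{-1/d}$, so that $mr^d=C_2^d/V$. For $C_2$ large we get $J\ge cmr^{d-1}$. The integral in the lemma is then at least $cmV^{\gamma+2s}r^{-2s}\ge cmV^\gamma X^{2s/d}$.

This choice of $r$ is allowed if $X\ge(C_2/c_1)^d$. For smaller $X$, the claimed lower bound is negative once $C$ is large. ∎

## 3. The barrier

Fix $\alpha\in(0,1]$ and set

$$q=d+5+\frac{d\gamma_+}{2s},\qquad \gamma_+=\max\{\gamma,0\}.$$

For parameters $K,R,n\ge1$ and $0<S\le R$, define

$$\lambda(y)=\min\Big\{\frac y{R^2},\ \Big(\frac y{S^2}\Big)^{\alpha},\ n\Big\},\qquad \rho(y)=\int_0^y\lambda(\eta)\frac{d\eta}\eta,\qquad G(v)=KR^{q-d-1}\langle v\rangle^{-q}e^{-\rho(|v|^2)}. \tag{3.1}$$

The truncation at $n$ makes $G$ decay only polynomially, which will guarantee a first contact point. All estimates will be uniform in $n$.

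The function $\lambda$ is nondecreasing. The function $\rho'=\lambda/y$ is continuous and nonincreasing, and equals $R^{-2}$ on $[0,R^2]$. It is piecewise a multiple of $1$, $y^{\alpha-1}$ or $y^{-1}$. Hence $\rho$ is $C^{1,1}$, increasing and concave, and

$$\lambda(y)\le\rho(y)\le \frac y{R^2},\qquad \rho'\le R^{-2},\qquad |\rho''|\le\min\Big\{\frac{\rho'}y,\ R^{-4}\Big\}\ \text{ a.e.} \tag{3.2}$$

Since $\rho(0)=0$, concavity implies that $\rho$ is subadditive. With (2.1) this gives the analogue of the key inequality of [LWW]:

$$\rho(|v|^2)\le\rho(|v+w|^2)+\rho(|u|^2)\qquad\text{for }w\perp v-u. \tag{3.3}$$

For the rest of this section, $f=f(v)\ge0$ is twice differentiable, satisfies (H), and touches $G$ from below at a point $v$:

$$f\le G\ \text{ on }\mathbb R^d,\qquad f(v)=G(v)=:m.$$

We write $\lambda=\lambda(|v|^2)$. **No constant in this section depends on $K,R,S$ or $n$.**

### 3.1 Decomposition at the contact point

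Let $\Omega=\{w:\langle v+w\rangle\ge V/3\}$. This set contains the ball $|w|\le 2V/3$. Insert

$$f(v+w)-m=\big[G(v+w)\mathbf 1_\Omega-m\big]-(G-f)(v+w)\mathbf 1_\Omega+f(v+w)\mathbf 1_{\Omega^c}$$

into (2.2). We obtain

$$Q(f,f)(v)=m\int f(u)|v-u|^{\gamma+2s}I(u)\,du-\mathcal D+\mathcal E+c_b\,m\,(f*|\cdot|^\gamma)(v), \tag{3.4}$$

where

$$I(u)=\mathrm{p.v.}\!\int\Big[\frac{G(v+w)}m\mathbf 1_\Omega-1\Big]\mu_{v-u}(dw),$$

and $\mathcal D,\mathcal E\ge0$ are the contributions of $(G-f)\mathbf 1_\Omega$ and $f\mathbf 1_{\Omega^c}$ respectively.

**Lemma 6.** $\mathcal E\le CmV^\gamma$.

*Proof.* If $w\notin\Omega$, then $|w|\ge2V/3\ge2|v+w|$. Write $u=v+h$, so that $h\perp w$ and $|h|\ge|w|$. Then

$$|u|^2=|v|^2+2(v+w)\cdot h+|h|^2\ge|v|^2.$$

Hence $|h|\le2|u|$ and $f(u)\le G(u)\le m(V/\langle u\rangle)^q\le m(2V/|h|)^q$. By (2.4) and $q>d+\gamma+2s$,

$$\mathcal E\le CmV^q\int_{\Omega^c}\frac{f(v+w)}{|w|^{d+2s}}\int_{h\perp w,\ |h|\ge|w|}|h|^{\gamma+2s+1-q}\,dh\,dw\le CmV^q\int_{\Omega^c}f(v+w)|w|^{\gamma-q}\,dw .$$

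The last expression is at most $CmV^\gamma$, because $|w|\ge2V/3$ and $\int f\le E_0$. ∎

### 3.2 Contact in the tail

This is the main estimate. It holds for every $\gamma>-d$ with $\gamma+2s\le2$.

**Proposition 7.** *There are $\Lambda\ge q$, $C_*\ge1$ and $c_*>0$, depending only on the data, such that if $R\ge C_*K$ and $\lambda\ge\Lambda$, then*

$$Q(f,f)(v)\le-c_*\lambda^sV^\gamma m .$$

*Proof.* Assume for now only that $\lambda\ge\max\{q,9\}$. Put $z=|v|^2$ and

$$\ell=\rho'(z)^{-1/2}=|v|/\sqrt\lambda .$$

Then $1\le R\le\ell\le|v|/3$ and $|v|\le V\le2|v|$.

*Step 1: second differences of $G$.* Let $\Phi(y)=\frac q2\log(1+y)+\rho(y)$. On $[z/2,2z]$, the monotonicity of $\lambda(\cdot)$ and of $\rho'$ gives $\frac12\le\ell^2\rho'\le2$. On the same interval, $\frac q{2(1+y)}\le q/z\le\ell^{-2}$. Therefore

$$\tfrac12\le\ell^2\Phi'\le3,\qquad|\Phi''|\le\Phi'/y\le\ell^{-4}\qquad\text{a.e. on }[z/2,2z].$$

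Set $F(y)=e^{\Phi(z)-\Phi(z+y)}$. Since $3\ell^2\le z/2$, it follows that

$$|F''(y)|\le10e^9\ell^{-4}\ \text{ for a.e. }|y|\le3\ell^2,\qquad F(y)\le1-\frac y{4\ell^2}\ \text{ for }0\le y\le\ell^2.$$

By (2.1), $G(v\pm w)/m=F(|w|^2\pm2u\cdot w)$. Expanding $F$ around $|w|^2$, we find an absolute constant $C_0$ such that

$$\frac{G(v+w)+G(v-w)}{2m}-1\le-\frac{|w|^2}{4\ell^2}+C_0\frac{|u|^2|w|^2}{\ell^4}\qquad\text{if }|w|\le\ell,\ \ |u||w|\le\ell^2. \tag{3.5}$$

Fix $\varepsilon\in(0,1/2]$ with $C_0\varepsilon^2\le1/8$.

*Step 2: slow partners, $|u|\le\varepsilon\ell$.* For $|w|\le\ell$, the right side of (3.5) is at most $-|w|^2/(8\ell^2)$. For $|w|>\ell$ we have $|w|\ge2|u|$, so $|v+w|\ge|v|$ and $G(v+w)\le m$. Since $|v-u|\ge\ell$, (2.3) gives

$$I(u)\le-c\ell^{-2s}.$$

These partners satisfy $|v|/2\le|v-u|\le2|v|$. Their total mass is at least $m_0-E_0/(\varepsilon R)^2$, which is at least $m_0/2$ if $C_*$ is large. Thus

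$$\int_{|u|\le\varepsilon\ell}f(u)|v-u|^{\gamma+2s}I(u)\,du\le-c\,\ell^{-2s}V^{\gamma+2s}\le-c\lambda^sV^\gamma. \tag{3.6}$$

*Step 3: fast partners, $|u|>\varepsilon\ell$.* Put $r=\varepsilon\ell^2/|u|<\ell$. For $|w|\le r$, (3.5) applies and its right side is at most $|w|^2/r^2$. For $|w|>r$, we use (3.3) in the form

$$\frac{G(v+w)}m\mathbf 1_\Omega\le3^qe^{\rho(|u|^2)}.$$

By (2.3),

$$I(u)\le Ce^{\rho(|u|^2)}r^{-2s}\le Ce^{\rho(|u|^2)}|u|^{2s}\ell^{-4s}.$$

The exponential factor is exactly cancelled by the bound $f(u)\le G(u)$. Using (2.5) and then $\ell\ge R$,

$$\begin{aligned}\int_{|u|>\varepsilon\ell}f(u)|v-u|^{\gamma+2s}I(u)\,du&\le CKR^{q-d-1}\ell^{-4s}\int_{|u|>\varepsilon\ell}|u|^{2s-q}|v-u|^{\gamma+2s}\,du\\&\le C\frac KR\Big(\frac R\ell\Big)^{q-d}\ell^{-2s}V^{\gamma+2s}\ \le\ C\frac KR\lambda^sV^\gamma .\end{aligned}\tag{3.7}$$

*Step 4: conclusion.* To estimate $f*|\cdot|^\gamma$, use the mass bound on $|u|\le|v|/2$. On the complement use $f\le G$, (2.5) and $|v|\ge R$. This gives $(f*|\cdot|^\gamma)(v)\le C(1+K/R)V^\gamma$.

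Insert this bound, (3.6), (3.7) and Lemma 6 into (3.4), and drop $-\mathcal D$:

$$Q(f,f)(v)\le mV^\gamma\Big[\Big(-c+C\frac KR\Big)\lambda^s+C\Big(1+\frac KR\Big)\Big].$$

Choose $C_*$ large, and then $\Lambda\ge\max\{q,9\}$ large. ∎

### 3.3 Contact in the core

From now on $\Lambda$ is fixed, $n>\Lambda$, and constants may also depend on $\alpha$.

If $\lambda\le\Lambda$, then $|v|^2\le\Lambda^{1/\alpha}R^2$ by (3.1). Consequently

$$V\le CR,\qquad\rho(|v|^2)\le C,\qquad X:=mV^{d+1}\ge cK(R/V)^{q-d-1}\ge cK. \tag{3.8}$$

**Proposition 8.** *Let $\gamma+2s\ge0$. There is $K_*\ge1$, depending only on the data and $\alpha$, such that if $K\ge K_*$ and $\lambda\le\Lambda$, then $Q(f,f)(v)<0$. If in addition $\gamma>0$, then $Q(f,f)(v)\le-R^\gamma m$.*

*Proof.* By (3.2) and (3.8), we have $G\ge cm$ and $|D^2G|\le CmV^{-2}$ a.e. on $B(v,V/2)$. We also have $G(v+w)\le Cm$ for $w\in\Omega$. So (2.3) gives $I(u)\le CV^{-2s}$. Since $0\le\gamma+2s\le2$, the first term of (3.4) is at most $CmV^\gamma$.

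On $B(v,V/2)$ we have $G-f\ge(cm-f)_+$. Lemma 5, with $cm$ in place of $m$, gives

$$\mathcal D\ge mV^\gamma\big(c_2X^{2s/d}-C\big)$$

for some constant $c_2>0$.

We claim that

$$c_b\,(f*|\cdot|^\gamma)(v)\le V^\gamma\big(\tfrac12c_2X^{2s/d}+C\big). \tag{3.9}$$

For $\gamma\ge0$ this follows from the mass and energy bounds. For $\gamma<0$, take $\eta>0$ and $0<\delta\le1/2$, and put $r=\eta VX^{-1/d}$. On $|u-v|<\min\{r,\delta V\}$ use $f\le Cm$. On $r\le|u-v|<\delta V$ use (2.6). On $|u-v|\ge\delta V$ use the mass bound. This gives

$$(f*|\cdot|^\gamma)(v)\le Cmr^{d+\gamma}+r^\gamma\omega(\delta)+E_0(\delta V)^\gamma\le V^\gamma\Big[\big(C\eta^{d+\gamma}+\eta^\gamma\omega(\delta)\big)X^{-\gamma/d}+E_0\delta^\gamma\Big].$$

Since $X^{-\gamma/d}\le1+X^{2s/d}$, choosing $\eta$ small and then $\delta$ small proves (3.9).

Together with Lemma 6, these estimates yield

$$Q(f,f)(v)\le mV^\gamma\big(C-\tfrac12c_2X^{2s/d}\big).$$

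By (3.8), this is at most $-\frac14c_2mV^\gamma X^{2s/d}<0$ when $K$ is large.

Finally, let $\gamma>0$. Then $(q-d-1)2s/d\ge\gamma$, and $R/V\ge c$. So (3.8) gives $V^\gamma X^{2s/d}\ge cK^{2s/d}R^\gamma$. Increasing $K_*$ proves the second assertion. ∎

## 4. Proofs of Theorems 1 and 2

Since $\lambda(y)\le\min\{y,n\}$, we have $\rho(y)\le1+n\log_+y$. Therefore

$$G(v)\ge e^{-1}R\,\langle v\rangle^{-q-2n}. \tag{4.1}$$

For a classical solution and fixed $n$, it follows that $f/G\to0$ as $|v|\to\infty$, uniformly in $(t,x)$. This remains true when $R$ and $S$ depend continuously on $t$.

Suppose that $f<G$ for small times but not for all times. By compactness of $\mathbb T^d$, there is a *first contact point* $(t_0,x_0,v_0)$ with $t_0>0$: we have $f\le G$ for $t\le t_0$, with equality at that point. There $\nabla_xf=0$, so $\partial_tf=Q(f,f)$.

### Proof of Theorem 1

Take $\alpha=p/2$ and $S=R$, so that $G$ is independent of time. If $\gamma+2s\ge0$, take $K=K_*$. If $\gamma+2s<0$, take $K\ge1$ so large that the quantity $cK$ in (3.8) exceeds $K_0$.

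We have $\rho(|v|^2)\le|v|^p/(\alpha R^p)$ and $q-d-1>0$. We can therefore choose $R\ge C_*K$, independently of $n$, so large that $G\ge2Ae^{-a|v|^p}$ everywhere. Then $f<G$ for small times.

At a first contact point, $Q(f,f)=\partial_tf\ge0$. If $\lambda\ge\Lambda$, this contradicts Proposition 7. If $\lambda\le\Lambda$ and $\gamma+2s\ge0$, it contradicts Proposition 8. If $\lambda\le\Lambda$ and $\gamma+2s<0$, then (3.8) contradicts $f\le K_0\langle v\rangle^{-d-1}$.

Hence $f<G$ on $[0,T]$. Use $\rho\ge\lambda$ and let $n\to\infty$:

$$f\le KR^{q-d-1}\exp\big(-\min\{(|v|/R)^2,(|v|/R)^p\}\big)\le eKR^{q-d-1}e^{-(|v|/R)^p}.\qquad∎$$

### Proof of Theorem 2

Take $\alpha=\gamma/(2-2s)$, which lies in $(0,1]$ because $\gamma+2s\le2$. Set

$$K=K_*,\qquad R_1=C_*K,\qquad S(t)=(\kappa t)^{-1/\gamma},\qquad R(t)=\max\{R_1,S(t)\},$$

where $\kappa>0$ is fixed so that $3\kappa/\gamma<\min\{c_*,1/\Lambda\}$. Let $\lambda_t,\rho_t,G_t$ be the corresponding functions (3.1). Note that

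$$(|v|^2/S(t)^2)^\alpha=(\kappa t|v|^\gamma)^{1/(1-s)}. \tag{4.2}$$

As $t\to0$ we have $R(t)\to\infty$. By (4.1), $f<G_t$ for small $t>0$.

Suppose $(t_0,x_0,v_0)$ is a first contact point. Put $z=|v_0|^2$, $V=\langle v_0\rangle$, $\lambda=\lambda_{t_0}(z)$ and $m=G_{t_0}(v_0)$.

For $0<t<t_0$, let $\eta=(t_0/t)^{1/\gamma}$. Then $S(t)=\eta S(t_0)$ and $R(t)\le\eta R(t_0)$. Hence $\lambda_t(y)\ge\lambda_{t_0}(y/\eta^2)$, and

$$\rho_t(z)\ge\rho_{t_0}(z/\eta^2)\ge\rho_{t_0}(z)-2\lambda\log\eta .$$

It follows that $f(t,x_0,v_0)\le G_t(v_0)\le(t_0/t)^{(q+2\lambda)/\gamma}m$, with equality at $t=t_0$. At the contact point we therefore have

$$Q(f,f)=\partial_tf\ge-\frac{q+2\lambda}{\gamma t_0}\,m. \tag{4.3}$$

Recall that $\Lambda\ge q$. There are two cases.

* If $\lambda\ge\Lambda$, use $\lambda^{1-s}\le\kappa t_0V^\gamma$, which follows from (4.2). Then (4.3) gives $Q(f,f)\ge-\frac{3\kappa}\gamma\lambda^sV^\gamma m$. This contradicts Proposition 7.
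* If $\lambda\le\Lambda$, use $1/t_0=\kappa S(t_0)^\gamma\le\kappa R(t_0)^\gamma$. Then (4.3) gives $Q(f,f)\ge-\frac{3\Lambda\kappa}\gamma R(t_0)^\gamma m$. This contradicts Proposition 8.

So $f<G_t$ for $0<t\le T$. Put

$$P(t,v)=\min\{|v|^2/R_1^2,\ (\kappa t|v|^\gamma)^{1/(1-s)}\}.$$

For $|v|\ge R(t)$ we have $\lambda_t(|v|^2)=\min\{P,n\}$. Letting $n\to\infty$ gives

$$f(t,x,v)\le K\langle v\rangle^{-d-1}e^{-P(t,v)}\qquad\text{for }|v|\ge R(t).$$

For $|v|\le R(t)$ we have $P\le1$. It thus remains to show that $f\le M(t):=K'(1+t^{-d/(2s)})$ for a large constant $K'$. This is the bound of [S], and it also follows from Lemma 5. At a first contact point with the barrier $M(t)$, (2.2) and Lemma 5 give, for $K'$ large,

$$M'\le Q(f,f)\le MV^\gamma\big(C-cM^{2s/d}\big)\le-\tfrac c2M^{1+2s/d}\le-\tfrac c2(K')^{2s/d}\,\frac Mt .$$

For $K'$ large this contradicts $M'\ge-\frac d{2s}\frac Mt$. ∎

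## 5. Proof of Theorem 3

We use the following weak formulation. For $\phi=\phi(\tau,v)\in C_c^2([0,t]\times\mathbb R^d)$, the function $Y(\tau)=\iint f\phi\,dx\,dv$ is absolutely continuous, and

$$Y'=\iint f\,(\partial_\tau\phi+L\phi)\,dx\,dv,\qquad L\phi(v)=\int f(v_*)|v-v_*|^\gamma\int b(\theta)\big[\phi(v')-\phi(v)\big]\,d\sigma\,dv_*. \tag{5.1}$$

In the $\sigma$-integral one first averages over $\sigma$ at fixed $\theta$.

Fix a smooth $\psi:\mathbb R^d\to[-1,1]$ that equals $1$ on $\{2\le|v|\le3\}$ and $-1$ outside $\{1\le|v|\le4\}$. For $0\le\tau\le t$, set

$$\Psi=\psi(v/U)+\tau/t,\qquad\phi=\Psi_+^3 .$$

Then $0\le\phi\le8\cdot\mathbf 1_{\{U\le|v|\le4U\}}$ and $\phi(0,\cdot)\ge\mathbf 1_{\{2U\le|v|\le3U\}}$. We claim that, for every $\delta\in(0,1]$,

$$L\phi\ge-C_3U^\gamma\big(\delta^{2-2s}\Psi_+^2+\delta^{-2s}\phi\big). \tag{5.2}$$

Where $\Psi\le0$ this is clear, since $L\phi\ge0$ there. Where $\Psi>0$ we have $|v|\le4U$. Put $W=U+|v_*|$ and $\theta_0=\delta U/W$, so that $|v-v_*|\le4W$.

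For $\theta>\theta_0$, use $\phi(v')-\phi(v)\ge-\phi(v)$. These angles contribute at least $-C\theta_0^{-2s}\phi$ to the $\sigma$-integral.

For $\theta\le\theta_0$, convexity gives

$$\phi(v')-\phi(v)\ge3\Psi_+^2\,[\psi(v'/U)-\psi(v/U)].$$

At fixed $\theta$, the average of $v'-v$ is $-\sin^2(\theta/2)(v-v_*)$, and $|v'-v|\le2W\theta$. By Taylor's formula, the average of the bracket is at least $-C\theta^2W^2/U^2$. These angles contribute at least $-C\theta_0^{2-2s}(W/U)^2\Psi_+^2$.

The $\sigma$-integral is therefore at least $-C(W/U)^{2s}(\delta^{2-2s}\Psi_+^2+\delta^{-2s}\phi)$. Since $\int f(v_*)W^{\gamma+2s}dv_*\le CU^{\gamma+2s}$, (5.2) follows.

Now choose $\delta=(1+C_3tU^\gamma)^{-1/(2-2s)}$. Then $\partial_\tau\phi=3\Psi_+^2/t$ absorbs the first term of (5.2), so $Y'\ge-C_3U^\gamma\delta^{-2s}Y$. Hence

$$Y(t)\ge Y(0)\exp\big(-(1+C_3tU^\gamma)^{1/(1-s)}\big),$$

which proves the theorem. ∎

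## 6. Proof of Theorem 4

Assume (C). In the variables of Section 2,

$$Q^+(g,g)(v)\le C\int g(u)|v-u|^{\gamma+1-d}\int_{w\perp v-u,\ |w|\le|v-u|}g(v+w)\,dw\,du\qquad(g\ge0). \tag{6.1}$$

We first compare gain and loss for polynomial weights. Estimates of this type are known; see for instance [Z, Lemma 4.1].

**Lemma 9.** *There are $k\ge d+5$ and $C$, depending only on $d$ and the kernel, such that $0\le g\le N\langle\cdot\rangle^{-k}$ implies*

$$Q^+(g,g)(v)\le NV^{-k}\Big[\tfrac18\nu_g(v)+CV^{\gamma-2}\!\int g\langle u\rangle^2du\Big].$$

*Proof.* Put $\Theta(r)=(1+r^2/2)^{-k/2}$ and $\epsilon_k=\int_{\mathbb R^{d-1}}(1+|y|^2)\Theta(|y|)\,dy$. Then $\epsilon_k\to0$ as $k\to\infty$. We cover the domain of (6.1) by three regions. In the first two, $C$ is independent of $k$.

*Region $\langle u\rangle<V/k$.* Here $|v-u|\ge V/2$. By (2.1), $\langle v+w\rangle^2\ge(1-2k^{-2})(V^2+|w|^2/2)$, so $g(v+w)\le2NV^{-k}\Theta(|w|/V)$. The contribution is at most $C\epsilon_kNV^{-k}\nu_g$.

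*Region $\langle v+w\rangle<V/k$.* Here $|w|\ge V/2$. With $h=u-v$ we have $v\cdot h=(v+w)\cdot h$, and the same computation gives $g(v+h)\le2NV^{-k}\Theta(|h|/V)$. After applying (2.4), the kernel becomes $|h|^{\gamma+2-d}/|w|$. This is at most $|w|^{\gamma-d-1}|h|^2$, because $|h|\ge|w|$. Integrating in $h$, the contribution is again at most $C\epsilon_kNV^{-k}\nu_g$.

*The remaining region.* Here $g(v+w)\le k^kNV^{-k}$ and $|v-u|^\gamma\le C_kV^{\gamma-2}\langle u\rangle^2$. This gives the second term in the lemma.

It remains to fix $k$ large. ∎

The comparison step combines monotone iteration with an energy argument, in the spirit of the uniqueness proof of [MW].

**Lemma 10.** *Let $f$ be a mild solution with $\int f\langle v\rangle^2dv\le E_0$. Let $G(t,v)\ge0$ be $C^1$ in $t$ and decay faster than every power of $|v|$, uniformly on $[0,T]$. Suppose $f_0\le G(0)$, and suppose that*

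$$Q^+(g,g)\le\partial_tG+\nu_fG\qquad\text{whenever }0\le g\le\min\{f,G\}. \tag{6.2}$$

*Then $f\le G$ a.e.*

*Proof.* Put $g_0=0$. Define $g_{j+1}$ by solving, along characteristics,

$$(\partial_t+v\cdot\nabla_x+\nu_f)g_{j+1}=Q^+(g_j,g_j),\qquad g_{j+1}(0)=f_0 .$$

By induction, using (6.2), $g_j\le g_{j+1}\le\min\{f,G\}$. Let $g$ be the limit and put $h=f-g\ge0$. By monotone convergence,

$$(\partial_t+v\cdot\nabla_x)g=Q(g,g)-\nu_hg .$$

Since $g\le G$, we have $\int Q(g,g)\langle v\rangle^2dv=0$. Therefore

$$\iint g(t)\langle v\rangle^2=\iint f_0\langle v\rangle^2-\int_0^t\!\!\iint\nu_h\,g\langle v\rangle^2 .$$

On $\mathbb R^d$, this identity is obtained with a cutoff $\chi(x/L)$. The flux term tends to zero as $L\to\infty$: use $g\le f$ for $|v|\le\sqrt L$ and $g\le G$ for $|v|>\sqrt L$.

Subtract the identity from the energy inequality for $f$. Since $\nu_h\le CV\int h\langle u\rangle^2du$ and $g\le G$, we get

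$$\iint h(t)\langle v\rangle^2\le C_G\int_0^t\!\!\iint h\langle v\rangle^2.$$

Gronwall's lemma gives $h=0$. ∎

*Proof of Theorem 4.* For $1\le N\le R$, take

$$G=N\langle v\rangle^{-k}e^{-(|v|/R)^p}.$$

Let $0\le g\le\min\{f,G\}$, and set $\tilde g=ge^{(|v|/R)^p}\le N\langle v\rangle^{-k}$. By (2.1) and the subadditivity of $y\mapsto y^{p/2}$,

$$e^{(|v|/R)^p}Q^+(g,g)\le Q^+(\tilde g,\tilde g).$$

Moreover, $\tilde g\le ef+N\langle v\rangle^{-k}\mathbf 1_{\{|v|>R\}}$. The integral of the last term against $\langle v\rangle^2$ is at most $CNR^{-3}\le CR^{-2}$. Lemma 9 now gives

$$Q^+(g,g)\le G\big[\tfrac12\nu_f+C_1R^{-2}V^\gamma+C_1V^{\gamma-2}\big], \tag{6.3}$$

where $C_1$ depends only on $d$, the kernel and $E_0$.

*Part (b).* Take $p=2$ and $N=R=R_0e^{2C_1t}$, with $R_0\ge1$ so large that $f_0\le G(0)$. Then

$$\partial_t\log G=2C_1+4C_1|v|^2/R^2\ge C_1V^{\gamma-2}+C_1R^{-2}V^\gamma .$$

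Thus (6.3) implies (6.2), and Lemma 10 applies.

*Part (a).* By (2.7), $\nu_f\ge\nu_0V^\gamma$ for some $\nu_0>0$ depending only on the data. Fix $V_1\ge1$ with $C_1V_1^{-2}\le\nu_0/4$. We take $N$ and $R$ constant in time, with $R\ge V_1$. For $V\ge V_1$, (6.3) gives $Q^+(g,g)\le\nu_fG$.

For $V\le V_1$ we use the entropy bound and $g\le\min\{f,N\}$. Let $L>1$, and split (6.1) into three parts.

* The part where $f(u)>L$ is at most $CNV^\gamma\int_{f>L}f\langle u\rangle\,du$. By Cauchy–Schwarz, this is at most $CNV^\gamma(\log L)^{-1/2}$.
* The part where $|w|\le|v-u|/L$ is at most $CNV^\gamma L^{1-d}$.
* In the remaining part, $g(u)\le L$ and $|w|\le|v-u|\le L|w|$. By (2.4), it is at most $C_L\int g(v+w)|w|^\gamma dw\le C_LV^\gamma$.

On the other hand, $\nu_fG\ge e^{-1}\nu_0V_1^{-k}NV^\gamma$ for $V\le V_1$. Choosing $L$ large and then $N$ large gives $Q^+(g,g)\le\nu_fG$ in this range as well.

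Increase $N$ so that $Ae^{-a|v|^p/2}\le N\langle v\rangle^{-k}$, and set $R=\max\{N,V_1,(2/a)^{1/p}\}$. Then $f_0\le G$ and (6.2) holds. Lemma 10 gives $f\le G$. ∎
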